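\documentclass[reqno]{amsart}
\usepackage{amscd,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{subsection}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
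\newcommand{\cl}{\heartsuit}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\Otop}{\cO^{\mathrm{top}}}
\newcommand{\Br}{\widehat{\mathrm{Br}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title[An $E_\infty$ structure on K3 cohomology]{A quadratic Serre--Tate parameter and an $E_\infty$ structure on K3 cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime not dividing $2d$. We construct a sheaf of even, weakly periodic $E_\infty$ ring spectra on the finite-height locus of the moduli stack over $\Z_{(p)}$ of polarized K3 surfaces of degree $2d$. Its formal group is the formal Brauer group. This is the K3 analogue of the sheaf which defines topological modular forms, with heights running up to ten. Its chromatic layers are joined by a quadratic refinement of the extension of $p$-divisible groups which Ando and Morava found in the fixed-point formula for the free loop space.
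\end{abstract}

\maketitle

\begin{quote}
\emph{\dots ainsi nomm\'ees en l'honneur de Kummer, K\"ahler, Kodaira et de la belle montagne K2 au Cachemire.}

\hfill ---Andr\'e Weil, on K3 surfaces
\end{quote}

\section{Introduction}

The multiplicative group has height one and belongs to $K$-theory. Elliptic curves reach height two and belong to elliptic cohomology. Artin and Mazur \cite{ArM} attach to a K3 surface $X$ a one-dimensional formal group $\Br_X$, whose height in characteristic $p$ is one of $1,\dots,10,\infty$, and it is an old hope \cite{Th} that this group belongs to a cohomology theory as well.

Szymik used the Landweber exact functor theorem to construct such K3 spectra at points of finite height, as rings in the homotopy category \cite{Sz1}. He refined those attached to the local moduli of ordinary surfaces to $E_\infty$ rings \cite{Sz2}. To take sections over the moduli stack one needs more, namely an analogue of the Goerss--Hopkins--Miller sheaf on the moduli of elliptic curves. As far as we know, none has been constructed.

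The difficulty is to pass coherently from one height to the next. Ando and Morava \cite{AM} examined this passage when they asked why Witten's fixed-point formula on the free loop space appears to raise chromatic height. They traced the formula to the quotient of a formal group $F$ by a cyclic subgroup $(q)$, and modelled its $p$-torsion by an extension
\begin{equation}\label{eq:tate}
 F[p^\infty]\longrightarrow \mathrm{Tate}(F)[p^\infty]\longrightarrow \Qp/\Zp .
\end{equation}
This extension is universal, so that the generator $q$ of the Morava $E$-theory of $\mathbb{C}P^\infty$ is a Serre--Tate parameter. Lurie's theorem \cite{E2,BL} is a global form of the mechanism. It gives a sheaf of $E_\infty$ rings on a stack whose deformations are controlled by a one-dimensional $p$-divisible group of constant height.

Lurie's theorem does not apply to K3 surfaces, for two reasons. At a point of height $h$, the primitive cohomology determines an extension $\bK$ of an \'etale group of height $21-2h$ by $\Br_X$. The height $21-h$ of $\bK$ changes from one stratum to the next. Moreover $\bK$ has only $20-h$ deformation parameters, while the polarized surface has $19$.

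Our first result realizes the missing $h-1$ parameters in topology. They lie in the exterior square of $\Br_X$, which by Ravenel and Wilson \cite{RW} is the formal group attached to $K(\Z,3)$. We use this to define a moduli problem over $E_\infty$ rings, consisting of an extension of type \eqref{eq:tate} and a quadratic refinement of it, whose classical shadow controls all $19$ parameters (Propositions \ref{prop:realize} and \ref{prop:compare}).

Our second result is that these moduli problems fit together across all the strata. We obtain \emph{a sheaf $\Otop$ of even, weakly periodic $E_\infty$ rings on the \'etale site of the finite-height locus of the moduli stack of polarized K3 surfaces of degree $2d$ over $\Z_{(p)}$, for every $p\nmid 2d$, with $\pi_0\Otop=\cO$ and with formal group $\Br$} (Theorem \ref{thm:K3}). It comes from an analogue of Lurie's theorem for orthogonal groups of any rank (Theorem \ref{thm:main}).

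The free loop space explains why the strata fit. When the height drops by one, the \'etale part of $\bK$ grows by two. One of the new parameters is the $q$ of \eqref{eq:tate}. The other comes from the exterior square, through the splitting $\mathcal{L}K(\Z,3)\simeq K(\Z,3)\times K(\Z,2)$. Together they span a hyperbolic plane.

Several ingredients are due to others. The deformation theory of K3 surfaces of finite height goes back to Nygaard and Ogus \cite{NO}, and Serre--Tate coordinates with several slopes to Moonen \cite{Mo}. We use the subject in the form given to it by the $F$-gauges of Drinfeld and Bhatt--Lurie \cite{Bh} and the theorems of Gardner and Madapusi \cite{GM}. The relation between loop spaces and change of height was developed by Stapleton \cite{St} and by Lurie \cite{E3}, whose calculation for Eilenberg--Mac Lane spaces extends \cite{RW,HL} and is our main topological input. Assembly from chromatic layers follows the pattern of \cite{Be}. What is new is the moduli problem of \S\ref{sec:quadratic} and its compatibility with change of height.

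\subsection{Flat sheaves}

Throughout, $p$ is odd. Let $\cA$ be the $\infty$-category of $p$-complete, even, weakly periodic $E_\infty$ rings $A$ for which $A_0=\pi_0A$ has no $p$-torsion. We bound cardinalities by a sufficiently large cardinal. A map in $\cA$ is a \emph{cover} if it is faithfully flat on $\pi_0/p$. Tensor products of rings are $p$-completed. Covers are stable under base change in $\cA$, the functor $\pi_0$ preserves their \v Cech nerves, and $p$-complete modules and algebras descend along them.

We write $\Spf A$ for the functor corepresented by $A$. For any functor $Z$ from $\cA$ to spaces, put
\[
 \cO(Z)=\lim_{A,\ z\in Z(A)}A .
\]
This is unchanged by sheafification. A \emph{module over $A$} will mean, in \S\S\ref{sec:square}--\ref{sec:quadratic}, a sheaf of connective $H\Z_{(p)}$-modules on the objects of $\cA$ under $A$.

\emph{Classical} stacks are fpqc stacks on rings in which $p$ is nilpotent, evaluated on $p$-complete rings by passage to the limit. Flatness of maps of $p$-complete rings is meant modulo powers of $p$. The superscript $\cl$ denotes the classical object underlying a spectral one, and $\LL$ is the algebraic cotangent complex.

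\section{Oriented $p$-divisible groups and their exterior squares}\label{sec:square}

\subsection{Formally \'etale algebras}

\begin{Lemma}\label{lem:lift}
Let $A\in\cA$, and let $C$ be a $p$-complete, $p$-torsion-free $A_0$-algebra with $\LL_{C/A_0}\otimes\Fp=0$. There is an $A$-algebra $\tilde C\in\cA$ with $\pi_0\tilde C=C$ such that
\[
 \Map_A(\tilde C,A')\simeq\Hom_{A_0}(C,A'_0)
\]
for every $A$-algebra $A'\in\cA$.
\end{Lemma}

\begin{proof}
The topological cotangent complex also vanishes mod $p$ \cite[\S25.3]{SAG}, so it has no nonzero maps to $p$-complete modules. The Postnikov tower of $\tau_{\geq0}A$ consists of square-zero extensions by shifts of invertible $A_0$-modules. By the obstruction theory of \cite[\S7.4]{HA}, $C$ lifts uniquely through this tower, to an algebra $C'$ with homotopy $C\otimes_{A_0}\pi_{\geq0}A$. Put $\tilde C=C'\otimes_{\tau_{\geq0}A}A$. The same obstruction theory, applied to the Postnikov tower of $\tau_{\geq 0}A'$, computes the mapping space.
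\end{proof}

\subsection{Oriented groups}

An \emph{orientation} of a $p$-divisible group $\bG$ over $A\in\cA$ is an orientation of its identity component in the sense of \cite{E2}. It identifies the formal group of $\bG^\cl$ with the Quillen formal group of $A$, and hence its module $\omega$ of invariant differentials with $\pi_2A$. Let $\cB_r(A)$ be the space of oriented $p$-divisible groups of height $r$. Let $\cB_r^\cl$ be the classical stack of $p$-divisible groups of height $r$ and dimension one.

Let $E_0=\Zp[[u_1,\dots,u_{r-1}]]$ be the Lubin--Tate ring of height $r$, \emph{with the $p$-adic topology}. The map $\Spf E_0\to\cB_r^\cl$ is formally \'etale. Indeed the $p$-completed cotangent complex of $E_0$ is free on the $du_i$, and the Kodaira--Spencer map is invertible because it is so at the closed point. Applied to $E_0/p$, \cite[Theorems 3.4.1 and 6.0.3]{E2} give $E\in\cA$ with $\pi_0E=E_0$ and
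\begin{equation}\label{eq:lurie}
 \Map(E,A)\simeq\cB_r(A)\times_{\cB_r^\cl(A_0)}\Hom(E_0,A_0).
\end{equation}

\begin{Lemma}\label{lem:E}
For any $\Spf C\to\cB_r^\cl$, the fiber product with $\Spf E_0$ is $\Spf C_1$, where $C\to C_1$ is faithfully flat and $\LL_{C_1/C}\otimes\Fp=0$. For any $\Spf A\to\cB_r$, with $C=A_0$, the fiber product with $\Spf E$ is $\Spf\tilde C_1$.
\end{Lemma}

\begin{proof}
The stack of truncated groups of level $k$ is a smooth Artin stack with affine diagonal, and $\Spf E_0$ is formally smooth over it \cite{Il}. Both are noetherian modulo powers of $p$, so this map is flat, with projective cotangent complex. It is surjective, since over an algebraically closed field a point of $\cB_r^\cl$ is determined by the height of its formal group, and all these heights occur on $\Spec E_0/p$.

Passing to the limit over $k$, we find that $C\to C_1$ is faithfully flat, with cotangent complex flat in degree zero. That complex vanishes because the map is formally \'etale. The last assertion follows from \eqref{eq:lurie} and Lemma \ref{lem:lift}.
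\end{proof}

\subsection{The exterior square}

We denote $p$-divisible groups by bold letters and their Tate modules by the corresponding plain letters, so that $K=\lim_k\bK[p^k]$ and $K/p^k=\bK[p^k]$. A \emph{lattice} is the Tate module of an \'etale $p$-divisible group. Tensor products with lattices, and their symmetric and exterior squares, are formed over $\Zp$.

A classical $p$-divisible group $\bK$ of dimension one and height $h$ has an exterior square $\wedge^2\bK$. This is a $p$-divisible group of height $\binom h2$ and dimension $h-1$. It carries alternating pairings $\bK[p^k]\times\bK[p^k]\to(\wedge^2\bK)[p^k]$, which identify the Cartier dual of the target with the scheme of alternating pairings from $\bK[p^k]$ to $\Gm$; see \cite[\S3.5]{HL} and \cite{He}.

Now let $\bK$ be oriented over $A\in\cA$. Let $\Lambda^2K$ be the antisymmetric summand of the module $K\otimes_{\Z}K$, and put $X_k=\Omega^\infty(\Lambda^2K/p^k)$.

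\begin{Proposition}\label{prop:square}
The $A$-algebra $\cO(X_k)$ is finite flat, and its formation commutes with base change in $\cA$. Its $\pi_0$ is the ring of functions on $(\wedge^2\bK^\cl)[p^k]$, compatibly with the pairings.
\end{Proposition}

\begin{proof}
Let $\mathcal{T}$ be the $\infty$-category of spaces $BH$, for $H$ a finite abelian $p$-group with dual $H^*$. The orientation extends $H\mapsto\Hom(H^*,\bK)$ to a product-preserving functor on $\mathcal{T}$ \cite[Theorem 3.5.5]{E3}. Let $\rho$ be its colimit-preserving extension to presheaves. Then $\cO(\rho Z)$ is by definition the tempered cohomology $A_{\bK}^Z$. Since $\rho$ preserves colimits and finite products, it commutes with tensor products of connective $\Z/p^k$-modules.

Consider the presheaves of $\Z/p^k$-modules
\[
 D_i(BH)=\tau_{\geq0}\bigl(C^*(BH;\Z/p^k)[i]\bigr).
\]
The presheaf $D_1$ is represented by $B\Z/p^k$, so $\rho D_1=\bK[p^k]$. Forming $\Lambda^2$ over $\Z/p^k$, we see that $X_k$ is the sheafification of $\rho\,\Omega^\infty\Lambda^2D_1$. The cup product gives a map
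\begin{equation}\label{eq:cup}
 \Lambda^2D_1\longrightarrow D_2 ,
\end{equation}
and we claim that on underlying spaces it is an equivalence in tempered cohomology.

Give $\mathcal{T}$ the topology generated by surjections $H'\to H$. These go to faithfully flat maps under $\rho$, and their \v Cech nerves go to \v Cech nerves. Hence $BH\mapsto A_{\bK}^{BH}$ is a sheaf, and so is each of its pointwise Postnikov truncations. It is therefore hypercomplete.

Every $H$ is a quotient of some $\Zp^m$, so it suffices to check \eqref{eq:cup} after taking the colimit over the groups $(\Z/p^j)^m$ as $j\to\infty$. There the cohomology ring becomes an exterior algebra on a free $\Z/p^k$-module $P$, and $D_1$ becomes $\Z/p^k[1]\oplus P$. Both sides of \eqref{eq:cup} become $\Z/p^k[2]\oplus P[1]\oplus\Lambda^2P$, and the map is an equivalence.

Thus $\cO(X_k)$ is the tempered cohomology of the Eilenberg--Mac Lane space $K(\Z/p^k,2)$. By \cite[Theorem 4.4.16]{E3} this is finite flat, and the cup product identifies its $\pi_0$ as stated. This description is compatible with base change.
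\end{proof}

It follows that $\cO(X_k^m)=\cO(X_k)^{\otimes m}$. So $\Spf\cO(X_k)$ is a module, and every map from $\Lambda^2K/p^k$ to a module with affine underlying sheaf factors uniquely through it.

\begin{Definition}
Put $\lambda K=\lim_k\Spf\cO(X_k)$. For a classical group $\bK$, let $\lambda K$ be the Tate module of $\wedge^2\bK$.
\end{Definition}

The module $\lambda K$ is represented by a cover of $A$, whose $\pi_0$ represents $\lambda K^\cl$. It is functorial in $\bK$, and its definition does not refer to the choice of orientation. If $U$ is a lattice, then
\begin{equation}\label{eq:split}
 \lambda(G\oplus U)\simeq\lambda G\oplus(G\otimes U)\oplus\Lambda^2U,
\end{equation}
because the last two summands are already affine modulo $p^k$.

\begin{Example}
Let $\bK=\bG\oplus\Qp/\Zp$, which is \eqref{eq:tate} at $q=0$. The tempered cohomology of a $p$-finite space with respect to $\bK$ is that of its free loop space with respect to $\bG$ \cite{E3}. The formula $\lambda K=\lambda G\oplus G$ expresses the splitting $\mathcal{L}K(\Z/p^k,2)\simeq K(\Z/p^k,2)\times K(\Z/p^k,1)$.
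\end{Example}

\section{A quadratic refinement of $\mathrm{Tate}(F)$}\label{sec:quadratic}

\subsection{A Koszul complex}

Let $\bK$ be oriented, and let $K\to U$ be the map of Tate modules of an epimorphism onto an \'etale group. The kernel $\bG$ inherits the orientation. The map $\Lambda^2K\to K\otimes U$ given by $x\wedge y\mapsto x\otimes\bar y-y\otimes\bar x$ factors through a map $\partial\colon\lambda K\to K\otimes U$. Put
\[
 Q(K\to U)=\cofib(\partial\colon\lambda K\to K\otimes U).
\]
This is a functor of the arrow $K\to U$. The map from $G\to0$ to $K\to U$, and the multiplication $K\otimes U\to\Sym^2U$, give a natural sequence
\begin{equation}\label{eq:koszul}
 \lambda G[1]\longrightarrow Q(K\to U)\longrightarrow\Sym^2U .
\end{equation}

This is a cofiber sequence. To see it, note that the splittings of $K\to U$ form a torsor under $\Hom(U,G)$, so we may assume that $K=G\oplus U$. In terms of \eqref{eq:split}, $\partial$ is zero on $\lambda G$, the identity on $G\otimes U$, and the usual inclusion on $\Lambda^2U$.

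\subsection{Change of height}

Fix an integer $n\geq2$, which will be $21$ for K3 surfaces, and put $m=\lfloor n/2\rfloor$. Let $S=\{r_1<\dots<r_j\}$ be a nonempty subset of $\{1,\dots,m\}$.

\begin{Definition}\label{def:P}
A point of $\cP_S(A)$ consists of a chain of $p$-divisible groups
\[
 \bG_1\subset\dots\subset\bG_j\subset\bK_j\subset\dots\subset\bK_1
\]
with \'etale quotients, where $\bG_a$ has height $r_a$ and $\bK_a$ has height $n-r_a$; an orientation of their common identity component; and a point
\[
 c=(c_{ab})\in\lim_{b\leq a}\ \Omega^\infty Q(K_b\to K_b/G_a)(A).
\]
The limit is over the intervals $[b,a]$, ordered by inclusion. We require that the image of each $c_{aa}$ in $\Sym^2(K_a/G_a)$ be nondegenerate.
\end{Definition}

Forgetting terms of the chain gives maps $\cP_S\to\cP_{S'}$ for $S'\subset S$, and makes $\cP_S$ a functor of $S$. The same definition, with classical one-dimensional groups and no orientation, gives classical stacks $\cP_S^\cl$. There are maps $\cP_S(A)\to\cP_S^\cl(A_0)$, natural in $A$ and $S$.

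\begin{Lemma}\label{lem:flags}
The fiber of $\cP_S\to\cP_{\{r_1\}}$ over a point is the sheaf of flags of isotropic direct summands $W_2\subset\dots\subset W_j$ of the quadratic lattice $U=K_1/G_1$, with $\rk W_a=r_a-r_1$. The same holds classically.
\end{Lemma}

\begin{proof}
A chain with given $\bG_1\subset\bK_1$ is the same as a chain of summands $W_a=G_a/G_1$ and $W'_a=K_a/G_1$ of $U$. By \eqref{eq:koszul}, the map
\[
 Q(K_b\to K_b/G_a)\longrightarrow Q(K_1\to K_1/G_a)
\]
is pulled back from the inclusion $\Sym^2(W_b'/W_a)\subset\Sym^2(U/W_a)$. So it is a monomorphism on $\Omega^\infty$. The limit of the targets is $\Omega^\infty Q(K_1\to U)$.

Hence $c$ is determined by $c_{11}$, subject to one condition for each $a$. If $c_U\in\Sym^2U$ is the image of $c_{11}$, then the image of $c_U$ in $\Sym^2(U/W_a)$ must be a nondegenerate element of $\Sym^2(W'_a/W_a)$.

Use $c_U$ to identify $U$ with its dual. The element in question is then the map $W_a^\perp\to U/W_a$, and the condition says that its image is $W_a'/W_a$. In that case its kernel $W_a\cap W_a^\perp$ is a summand of rank $(n-r_1-r_a)-(n-2r_a)=\rk W_a$. So $W_a$ is isotropic and $W'_a=W_a^\perp$. The converse is clear.
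\end{proof}

\subsection{An atlas}

Take $E$ of height $r_1$. Let $Y$ be the disjoint union of copies of $\Spf E$, one for each of the finitely many isomorphism classes of nondegenerate quadratic $\Zp$-modules $U_0$ of rank $n-2r_1$ with a flag as in Lemma \ref{lem:flags}. Define $Y\to\cP_S$ by taking $\bG_1$ universal, $K_1=G_1\oplus U_0$, and $c_{11}$ the image of the symmetric tensor $c_{U_0}\in U_0\otimes U_0$.

\begin{Lemma}\label{lem:atlas}
For every $\Spf C\to\cP_S^\cl$, the fiber product with $Y^\cl$ is $\Spf C'$, where $C\to C'$ is faithfully flat and $\LL_{C'/C}\otimes\Fp$ has Tor-amplitude in homological degrees $[0,1]$. For every $\Spf A\to\cP_S$, the fiber product with $Y$ is represented by a cover of $A$, whose $\pi_0$ represents the classical fiber product.
\end{Lemma}

\begin{proof}
An isomorphism with a point of $Y$ is chosen in four steps.
\begin{enumerate}
\item An identification of $\bG_1$ with a pullback of the universal group. This is the cover of Lemma \ref{lem:E}.
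\item An isomorphism of $U$, with its form and flag, with one of the $U_0$. This is a profinite \'etale cover.
\item A splitting of $K_1\to U$. This is a torsor under $\Hom(U,G_1)$.
\item A path from $c_{11}$ to the standard point. By \eqref{eq:koszul} this is a torsor under $\lambda G_1$.
\end{enumerate}
The groups in (3) and (4) are represented by covers, and their $\pi_0$ represent the corresponding classical groups. By descent the same is true of their torsors. Classically these torsors are limits of torsors under finite flat group schemes, which are syntomic. This gives the bound on the cotangent complex.
\end{proof}

\subsection{Realization}

Given a map $x\colon\Spf R\to\cP_S^\cl$, define a functor on $\cA$ by
\begin{equation}\label{eq:Z}
 \cZ(A)=\cP_S(A)\times_{\cP_S^\cl(A_0)}\Hom(R,A_0).
\end{equation}

\begin{Proposition}\label{prop:realize}
Suppose that $R$ is $p$-complete and $p$-torsion-free, that $\LL_{R/\Zp}\otimes\Fp$ is a projective $R/p$-module, and that $x$ is formally \'etale. Then $\cO(\cZ)$ lies in $\cA$. There are natural isomorphisms of $\pi_0\cO(\cZ)$ with $R$, and of its Quillen formal group with the formal group of $x^*\bG_1$.
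\end{Proposition}

\begin{proof}
By Lemma \ref{lem:atlas} the \v Cech nerve of $Y\to\cP_S$ is $\Spf E^{\bullet}$, for a cosimplicial object $E^\bullet$ of $\cA$, and $\Spf E_0^\bullet$ is the \v Cech nerve of $Y^\cl\to\cP_S^\cl$. Let $\Spf R^\bullet$ be the pullback of the latter along $x$. It is the \v Cech nerve of a faithfully flat map $R\to R^0$.

The complex $\LL_{R^0/\Zp}\otimes\Fp$ lies in degrees $[0,1]$ by Lemma \ref{lem:atlas}, and $\LL_{E_0^0/\Zp}\otimes\Fp$ is projective. So $\LL_{R^0/E_0^0}\otimes\Fp$ lies in degrees $[0,1]$. Since $E^0_0\to R^0$ is formally \'etale, this complex is zero. By flat base change, $\LL_{R^i/E_0^i}\otimes\Fp=0$ for all $i$.

The pullback of $\cZ$ to $\Spf E^i$ is the functor
\[
 A\longmapsto\Map(E^i,A)\times_{\Hom(E^i_0,A_0)}\Hom(R^i,A_0).
\]
By Lemma \ref{lem:lift} it is corepresented by some $\tilde R^i\in\cA$ with $\pi_0\tilde R^i=R^i$. These form the \v Cech nerve of a cover of $\cZ$, so $\cO(\cZ)=\Tot\tilde R^\bullet$.

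The orientation identifies $\pi_{2k}\tilde R^\bullet$ with $\omega^k\otimes_RR^\bullet$. By flat descent the spectral sequence of the totalization collapses, and $\pi_{2k}\cO(\cZ)=\omega^k$, while the odd groups vanish. The isomorphisms of formal groups over the $R^i$ descend to $R$. All these identifications are induced by tautological maps to the rings $A_0$, for points of $\cZ(A)$, so they are natural.
\end{proof}

\section{Gauges of K3 type}

\subsection{Recollections}\label{sec:recall}

By a \emph{gauge} over a $p$-complete ring $C$ we mean a vector bundle on the syntomification $C^\syn$ \cite{Bh}. Gauges form an exact tensor category with duals. A gauge $M$ has a Hodge realization, which is a graded projective $C$-module $\bigoplus\gr_iM$. The degrees which occur are its \emph{weights}. We normalize weights and slopes so that both equal $1$ for the Breuil--Kisin twist $\cO\{1\}$. We use the following facts.

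\begin{enumerate}
\item[(a)] Gauges $M$ with weights in $\{0,1\}$ are equivalent to $p$-divisible groups $\bG$, covariantly, with $\dim\bG=\rk\gr_1M$. There is a natural identification of $R\Gamma(C^\syn,M/p^k)$ with the flat cohomology of $\bG[p^k]$ \cite{GM,MM}. In particular, gauges of weight $0$ correspond to lattices.
\item[(b)] Suppose that $M$ has weights $\leq1$, that $p$ is nilpotent in $C$, and that $J$ is a square-zero ideal. Then the fiber $R\Gamma(C,J;M)$ of $R\Gamma(C^\syn,M)\to R\Gamma((C/J)^\syn,M)$ is $\gr_1M\otimes J[-1]$. If the weights are $\leq0$, then $R\Gamma(C^\syn,M)$ has no cohomology in negative degrees \cite{GM}.
\item[(c)] Let $H$ be a smooth affine group over $\Zp$, with a cocharacter $\mu$ whose weights on the Lie algebra $\mathfrak h$ are $\leq1$. Then $H$-bundles of type $\mu$ on $C^\syn\otimes\Z/p^k$ form a smooth $p$-adic formal Artin stack. Its deformations are governed by lifts of the Hodge filtration: the tangent complex is $\mathfrak h_1\otimes^L\Z/p^k$, where $\mathfrak h_1$ is the weight-one part of the Hodge realization of the adjoint bundle \cite{GM}.
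\item[(d)] Over a perfect $\Fp$-algebra, gauges embed fully faithfully in $F$-crystals \cite{Bh}.
\end{enumerate}

\begin{Definition}
A gauge $V$ of rank $n$ is \emph{of K3 type} if it has a perfect symmetric form, and has weights $1,0,-1$ with multiplicities $1,n-2,1$. Let $\cK$ be the stack of these. Let $\cK_S$ be the stack of such $V$ together with a flag of isotropic subbundles $M_1\subset\dots\subset M_j$, with $\rk M_a=r_a$ and $\gr_1M_1=\gr_1V$.
\end{Definition}

For $V$ of K3 type and a nilpotent nonunital $C$-algebra $J$, put
\[
 \hat V(J)=H^1R\Gamma(C\oplus J,J;V).
\]
By (b), this functor is exact and has tangent module $\gr_1V$, so it is a one-dimensional formal group. If $M$ is a member of a flag, then $V/M$ has weights $\leq0$. By (a) and (b), the inclusion $M\subset V$ then identifies $\hat V$ with the formal group of the $p$-divisible group of $M$.

\subsection{Flags are \'etale}

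\begin{Lemma}\label{lem:etale}
The map $\cK_S\to\cK$ is formally \'etale. Let $C$ be complete with respect to an ideal $I$ containing $p$, and let $V\in\cK(C)$. Then restriction is a bijection from flags in $V$ to flags in the pullback of $V$ to the perfection of $C/I$.
\end{Lemma}

\begin{proof}
The determinant of $V$ can be trivialized on an \'etale double cover of $C$, so we may work with $H=SO_n$. A flag is then a reduction to a parabolic subgroup. The space $\mathfrak h_1$ consists of the transformations
\[
 z\longmapsto (v,z)e-(e,z)v,
\]
where $e$ has weight $1$ and $v$ has weight $0$. If $M$ is isotropic and contains $e$, such a transformation sends $z\in M$ to a multiple of $e$. So $\mathfrak h_1$ is contained in the Lie algebra of the parabolic.

By (c), the map of stacks at each level $k$ is \'etale. It is representable, because the parabolic is a subgroup. Thus flags in $V/p^k$ form an \'etale algebraic space over $C/p$. The sections of such a space are unchanged by nilpotent thickenings, by passage from $C/p$ to $C/I$ \cite{Ga}, and by perfection. Now take the limit over $k$.
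\end{proof}

\subsection{Comparison}

\begin{Lemma}\label{lem:wedge}
If the gauge $K$ corresponds to a one-dimensional $p$-divisible group $\bK$, then the gauge $\Lambda^2K$ corresponds naturally to $\wedge^2\bK$, compatibly with the pairings.
\end{Lemma}

\begin{proof}
The weights of $\Lambda^2K$ lie in $\{0,1\}$, so it corresponds to a $p$-divisible group $\bK'$. The wedge product of sections gives alternating pairings $\bK[p^k]\times\bK[p^k]\to\bK'[p^k]$, and hence a map $\wedge^2\bK\to\bK'$. By Lemma \ref{lem:E} it suffices to show that this is an isomorphism over $E_0$.

At an ordinary geometric point, $\bK=\mu_{p^\infty}\oplus(\Qp/\Zp)^s$ and $K=\cO\{1\}\oplus\cO^s$. Both groups are then $\mu_{p^\infty}^s\oplus(\Qp/\Zp)^{\binom s2}$, and the map is the identity. So on each $p^k$-torsion subgroup the map is an isomorphism over a nonempty open subset of $\Spec E_0$, and therefore over the fraction field. By Tate's theorem \cite{Ta} it is an isomorphism.
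\end{proof}

\begin{Proposition}\label{prop:compare}
There is an equivalence $\cK_S\simeq\cP_S^\cl$, natural in $S$, under which $M_a$ corresponds to $\bG_a$ and $M_a^\perp$ to $\bK_a$.
\end{Proposition}

\begin{proof}
We first construct the map. Write $K_b=M_b^\perp$. This gauge has weights in $\{0,1\}$, and $K_b/M_a$ has weight $0$, so (a) gives the required chain of groups.

For any surjection of gauges $K\to U$, put $Q(K\to U)=\cofib(\Lambda^2K\to K\otimes U)$. The cofiber sequence \eqref{eq:koszul} holds for these complexes by linear algebra. For $K_b\to K_b/M_a$, their sections agree with those of the earlier $Q$, by (a) and Lemma \ref{lem:wedge}.

Let $c_V\in V\otimes V$ be the inverse of the form. It gives compatible sections of the complexes $Q(V\to V/M_a)$. The map
\[
 Q(K_b\to K_b/M_a)\longrightarrow Q(V\to V/M_a)
\]
has cofiber $\Sym^2(V/M_a)/\Sym^2(K_b/M_a)$, a gauge of weights $\leq0$. By (b) it is a monomorphism on spaces of sections. The image of $c_V$ in $\Sym^2(V/M_a)$ is the inverse form of $K_a/M_a$. So our sections lift uniquely, and define a point $c$ as in Definition \ref{def:P}. The construction commutes with forgetting members of the flag.

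Flags in $V$ beginning with $M_1$ are the same as isotropic flags in the lattice $K_1/M_1$. By Lemma \ref{lem:flags}, it remains to prove that the map is an equivalence when $S$ has one element. Both stacks then lie over the stack of extensions $M\to K\to U$ with a nondegenerate form on $U$. By \eqref{eq:koszul}, $\cP_S^\cl$ is a gerbe over this stack, banded by $\lambda G$.

So is $\cK_S$. By (a), the extension splits flat-locally on $C$, and then $V$ is the orthogonal sum of $U$ and a gauge in which $M$ is Lagrangian. The isotropic complements to $M$ in the latter form a torsor under $\Lambda^2M$. This torsor too becomes trivial flat-locally, by (a). So locally $V=M\oplus U\oplus M^\vee$. The isometries of $V$ which fix $K$ are the maps $1+w$, where $w\colon M^\vee\to M$ is a section of $\Lambda^2M$.

Finally we compare the bands. Let $\iota\in M\otimes M^\vee$ be the canonical element, so that $c_V=c_U+\iota+\iota^t$. The image of $c_V$ in $V\otimes V/M$ is $c_U+\partial\theta$, where $\theta=\iota-\iota^t\in\Lambda^2V$. Thus $c$ is the point $c_U$, identified with $c_V$ by the path $\theta$. The isometry $1+w$ fixes $c_U$ and changes $\theta$ by $\pm2w$. So the map of bands is multiplication by $\pm2$, which is invertible.
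\end{proof}

\begin{Remark}
For $S=\{h\}$, the $n-2$ deformation parameters of $V$ are now visible as
\[
 (h-1)+(n-2h)+(h-1).
\]
The first term counts the parameters of Lubin and Tate. The second counts Serre--Tate parameters of the kind in \eqref{eq:tate}. The third is the dimension of $\wedge^2\bG$. When $h=1$ it is absent, and Proposition \ref{prop:realize} reduces to Lurie's theorem for $\bK$.
\end{Remark}

\section{Assembling the chromatic layers}

\subsection{The strata}\label{sec:strata}

Let $V$ be of K3 type over an algebraically closed field of characteristic $p$. Call it \emph{supersingular} if all its slopes are zero. Otherwise, since the Newton polygon is symmetric and lies above the Hodge polygon, the nonzero slopes are $\pm1/t$, each with multiplicity $t$, for some $t\leq m$. The break points of the Newton polygon then lie on the Hodge polygon.

Suppose that $V$ is defined over a perfect ring, with the same $t$ at every point. By Katz's theorem \cite[Theorem 2.4.2]{Ka} and (d), there is a canonical decomposition
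\begin{equation}\label{eq:slopes}
 V=M\oplus U\oplus M^\vee ,
\end{equation}
where $M$ is the part of slope $1/t$. It is isotropic of rank $t$, and $\gr_1M=\gr_1V$. Its $p$-divisible group is connected, so $\hat V$ has height $t$.

Now let $R$ be $p$-complete and $p$-torsion-free, with $R/p$ smooth over $\Fp$. Let $V\in\cK(R)$ have no supersingular fibers. The formal group $\hat V$ defines ideals $I_t=(p,v_1,\dots,v_{t-1})$, with $I_{m+1}=R$. The stratum of height $t$ is the affine open subset of $\Spec R/I_t$ on which $v_t$ is invertible.

For a noetherian $R$-algebra $C$, let $L_tC$ be the ring of functions on the formal completion of $\Spec C$ along this stratum; locally it is $C[v_t^{-1}]^\wedge_{I_t}$. Put
\[
 R_S=L_{r_1}L_{r_2}\cdots L_{r_j}R .
\]
These rings are noetherian, $p$-complete and flat over $R$, and they form a punctured cube as $S$ varies.

If $C$ is $I_t$-complete and $\hat C$ is its completion at $I_{t+1}$, then $C$ is the homotopy pullback of $L_tC\to L_t\hat C\leftarrow\hat C$. Descending induction on $t$ gives, for every finite projective $R$-module $P$,
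\begin{equation}\label{eq:fracture}
 P\simeq\holim_S\ P\otimes_RR_S .
\end{equation}

Frobenius is finite on $R/p$. Localization and completion preserve this property, and are flat with invertible relative Frobenius. Hence
\begin{equation}\label{eq:relperf}
 \LL_{R_S/R}\otimes\Fp=0 .
\end{equation}

\begin{Lemma}\label{lem:canonical}
The maps $\Spf R_S\to\cK$ lift to maps $\Spf R_S\to\cK_S$, naturally in $R$ and $S$.
\end{Lemma}

\begin{proof}
Over the perfection of $R_{\{t\}}/I_t$ we have the subbundle $M$ of \eqref{eq:slopes}. By Lemma \ref{lem:etale} it lifts uniquely to an isotropic subbundle $M^{(t)}$ of $V$ over $R_{\{t\}}$. We show by induction on the size of $S$ that the pullbacks to $R_S$ of the $M^{(t)}$, for $t\in S$, are nested.

Let $t=r_1$ and $S'=S-\{t\}$, so that $R_S=L_tR_{S'}$ is complete at $I_t$. For $h\in S'$, the gauge $V/M^{(h)}$ has weights $\leq0$, and so has slopes $\leq0$. Over the perfection of $R_S/I_t$, the map $M^{(t)}\to V/M^{(h)}$ therefore vanishes. So the subbundles form a flag over that ring. By Lemma \ref{lem:etale} this flag lifts to $R_S$. By the uniqueness in the same lemma, applied to each member, the lift consists of the given subbundles.

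Flags in a given $V$ form a set, so no further coherence is required.
\end{proof}

\subsection{The orthogonal form of Lurie's theorem}

\begin{Theorem}\label{thm:main}
Let $p$ be odd, and let $\cM$ be a smooth $p$-adic formal Deligne--Mumford stack over $\Zp$. Let $V$ be a gauge of K3 type on $\cM$ with no supersingular fibers, such that $\cM\to\cK$ is formally \'etale. Then there is a sheaf $\Otop_p$ of $E_\infty$ rings on the \'etale site of $\cM$ with the following properties.
\begin{enumerate}
\item For each \'etale $\Spf R\to\cM$, the ring $\Otop_p(R)$ is $p$-complete, even and weakly periodic. There are natural isomorphisms of its $\pi_0$ with $R$, and of its Quillen formal group with $\hat V$.
\item The sheaf has an automorphism $\psi$ which acts on $\pi_{2k}$ as multiplication by $2^k$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Lemma \ref{lem:canonical} and Proposition \ref{prop:compare} give maps
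\[
 x_S\colon\Spf R_S\longrightarrow\cK_S\simeq\cP_S^\cl ,
\]
natural in $R$ and $S$. The composite to $\cK$ is formally \'etale, by the hypothesis and \eqref{eq:relperf}. So is $\cK_S\to\cK$, by Lemma \ref{lem:etale}. Hence $x_S$ is formally \'etale. Moreover $\LL_{R_S/\Zp}\otimes\Fp$ is projective, by \eqref{eq:relperf}.

Let $\cZ_S(R)$ be the functor \eqref{eq:Z} attached to $x_S$. It is a pullback of functors of $R$ and $S$, and so is itself such a functor. Define
\[
 \Otop_p(R)=\holim_S\ \cO(\cZ_S(R)).
\]
By Proposition \ref{prop:realize}, each term is even, with $\pi_{2k}=\omega^k\otimes_RR_S$ and formal group the pullback of $\hat V$. Here $\omega$ is the module of invariant differentials of $\hat V$. These identifications are compatible as $S$ varies, since all the groups in a chain share one orientation. By \eqref{eq:fracture}, $\Otop_p(R)$ is even, with $\pi_{2k}=\omega^k$.

The isomorphisms between the Quillen formal group and $\hat V$ are the points of an affine $R$-scheme. We have compatible points over all the $R_S$, and hence one over $R$. The homotopy groups of $\Otop_p$ satisfy \'etale descent on affines and have no higher cohomology there. So $\Otop_p$ is a sheaf on affines, and it extends uniquely to the \'etale site. This proves (1).

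For (2), note that the functor $Q$ does not depend on the choice of orientation. Multiplying the orientation by $2$ is therefore an automorphism of $\cP_S$ over $\cP_S^\cl$, natural in $S$. The induced automorphism of $\Otop_p$ fixes $\pi_0$. It multiplies $\pi_2$ by $2$, because the isomorphism $\omega\to\pi_2A$ depends linearly on the orientation.
\end{proof}

\section{Application to K3 surfaces}

\subsection{The gauge of a K3 surface}

Let $p\nmid 2d$. The stack of K3 surfaces with a primitive polarization $\xi$ of degree $2d$ is a smooth Deligne--Mumford stack of relative dimension $19$ over $\Z_{(p)}$. Its Kodaira--Spencer map identifies the tangent bundle with $\Hom(H^0(\Omega^2),H^1(\Omega^1)_{\mathrm{prim}})$; see \cite{De,Ri}. Let $\cM_{2d}$ be the open substack obtained by removing the points of the special fiber at which $\Br$ has infinite height.

\begin{Lemma}\label{lem:K3}
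The $p$-adic completion of $\cM_{2d}$ carries a gauge $V$ of rank $21$ which satisfies the hypotheses of Theorem \ref{thm:main}, and $\hat V\cong\Br$.
\end{Lemma}

\begin{proof}
Let $f\colon X\to\Spf R$ be a family. The complex $Rf^\syn_*\cO$ is perfect and commutes with base change. Its Hodge, de Rham and crystalline realizations are the corresponding cohomologies of $X$ \cite{Bh,GL,MM}. The Hodge cohomology of $X$ is locally free and concentrated in even total degree. So the cohomology sheaves $\cH^0$, $\cH^2$, $\cH^4$ are gauges, the others vanish, and $\cH^0=\cO$.

The Chern class of $\xi$ is a section of $\cH^2\{1\}$, and $\xi^2/2d$ trivializes $\cH^4\{2\}$. The cup product is then a perfect form on $\cH^2\{1\}$. Both statements can be checked on Hodge cohomology. Let $V$ be the orthogonal complement of $\xi$. It is of K3 type, with $\gr_1V=H^2(X,\cO)$.

By \S\ref{sec:recall}(c), the differential of the map to $\cK$ is the variation of the Hodge filtration, that is, the Kodaira--Spencer map. So the map to $\cK$ is formally \'etale. A fiber is supersingular exactly when $\Br$ has infinite height \cite{ArM}.

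The syntomic cohomology of $\cO\{1\}$ on $X$ is the $p$-completion of $R\Gamma(X,\Gm)[-1]$ \cite{APC}. Relative to a nilpotent algebra $J$ over a ring in which $p$ is nilpotent, its third cohomology group is therefore $\Br_X(J)$. Compute this group by the Leray spectral sequence, using \S\ref{sec:recall}(b). The gauge $\cH^0\{1\}$ contributes only in degree $1$, and $\cH^4\{1\}$ contributes nothing. The gauge $\cH^2\{1\}=V\oplus\cO$ contributes $\hat V(J)$ in degree $3$. Hence $\hat V\cong\Br_X$.
\end{proof}

\subsection{K3 cohomology}

\begin{Theorem}\label{thm:K3}
Let $p\nmid2d$. There is a sheaf $\Otop$ of $E_\infty$ rings on the \'etale site of $\cM_{2d}$ with the following property. If $\Spec R\to\cM_{2d}$ is \'etale and classifies $X$, then $\Otop(R)$ is even and weakly periodic, and there are natural isomorphisms
\[
 \pi_{2k}\Otop(R)\cong H^0(X,\Omega^2_{X/R})^{\otimes k},\qquad
 \Spf\ \Otop(R)^0(\mathbb{C}P^\infty)\cong\Br_X .
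\]
\end{Theorem}

\begin{proof}
Write $\omega=H^0(X,\Omega^2_{X/R})$, and let $\hat R$ be the $p$-completion of $R$. Theorem \ref{thm:main} and Lemma \ref{lem:K3} give $\Otop_p(\hat R)$. To attach the generic fiber we use Sullivan's principle that purity implies formality, in the monoidal form of \cite{CH}.

Call a rational spectrum with an automorphism $\psi$ \emph{pure} if it is even and $\psi=2^k$ on $\pi_{2k}$. The ring $\Q[\psi^{\pm1}]$ is a principal ideal domain, so a pure object is the sum of its shifted homotopy groups. Summands of different degrees have no maps or extensions between them, since their eigenvalues differ. So the mapping spaces between pure objects are discrete, and $\pi_*$ is a symmetric monoidal equivalence from pure objects to evenly graded vector spaces.

By Theorem \ref{thm:main}(2), $\Otop_p(\hat R)[1/p]$ is pure. It is therefore naturally equivalent, as an $E_\infty$ ring, to the formal algebra $\bigoplus_k\Sigma^{2k}\omega^k\otimes_R\hat R[1/p]$. Define $\Otop(R)$ by the homotopy pullback
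\[
\begin{CD}
 \Otop(R) @>>> \Otop_p(\hat R)\\
 @VVV @VVV\\
 \bigoplus_k\Sigma^{2k}\omega^k[1/p] @>>> \Otop_p(\hat R)[1/p].
\end{CD}
\]
The arithmetic square for $\omega^k$ shows that this ring is even with $\pi_{2k}=\omega^k$. As before, it follows that $\Otop$ is a sheaf.

Over a $\Q$-algebra, an isomorphism of one-dimensional formal groups is the same as an isomorphism of their invariant differentials. So the identification with $\Br_X$ over $\hat R$ glues uniquely to one over $R[1/p]$, and gives the required isomorphism over $R$.
\end{proof}

The global sections of $\Otop$ form an $E_\infty$ ring of \emph{topological K3 forms}, with a descent spectral sequence
\[
 H^s(\cM_{2d},\omega^k)\Longrightarrow\pi_{2k-s}\Gamma(\cM_{2d},\Otop).
\]

\section{Concluding remarks}

The rank $21$ plays no part in Theorem \ref{thm:main}. Imai, Kato and Youcis \cite{IKY} construct the analogous gauge on the integral canonical model of a Shimura variety of abelian type at hyperspecial level, and prove a Serre--Tate theorem for it. The theorem therefore applies also to the non-supersingular loci of orthogonal Shimura varieties of signature $(n-2,2)$. These give $E_\infty$ rings of arbitrarily large height, from a family of groups other than the unitary groups of \cite{BL}.

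We have not treated the primes dividing $2d$. The prime $2$ enters in the splitting of $K\otimes K$ and in the comparison of bands in Proposition \ref{prop:compare}. We have also proved no uniqueness statement for $\Otop$, and we say nothing about the supersingular locus, where the formal group has infinite height.

The question behind \cite{AM} was whether Witten's passage to the free loop space reflects a general relation between adjacent chromatic layers. For K3 surfaces that relation, applied to $\mathbb{C}P^\infty$ and $K(\Z,3)$, is enough to join ten layers into one ring spectrum. It remains to find a class of manifolds with a genus taking values in this ring, as string manifolds have the Witten genus.

\end{document}
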